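\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\NN}{\mathcal N}
\newcommand{\GG}{\mathcal G}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\RR}{\mathcal R}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\arb}{arb}

\title{The stiffness exponent of the two-dimensional\\ Ising spin glass is negative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Edwards--Anderson spin glass in an $L\times L$ box of the square lattice, with Gaussian or more general symmetric log-concave couplings. We prove that the change in ground state energy caused by reversing the spins on one side of the box decays at least as fast as a power of $L$. This confirms the prediction, made in 1984 by McMillan and by Bray and Moore, that the stiffness exponent is strictly negative in two dimensions. The proof uses an identity in law between minimum $T$-joins and minimum spanning arborescences, together with a lower bound on twisted Laplacian determinants of planar networks.
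\end{abstract}

\section{Introduction}

The Edwards--Anderson model \cite{EA} is the Ising model with independent couplings of random sign. The usual way to test whether such a system can order is to ask how strongly it resists a twist. One reverses the boundary condition on one side of a large box, which forces a domain wall through the sample, and records the change in the ground state energy. For a planar ferromagnet this change is proportional to the side length $L$. For a spin glass it is expected to be of order $L^\theta$, where $\theta$ is called the \textit{stiffness exponent}.

The sign of $\theta$ is the basic input to the scaling theory of spin glasses. If $\theta>0$, then large excitations are expensive, and order should survive at low temperature. If $\theta<0$, then they are cheap, and order should exist only at zero temperature. Simulations have indicated for forty years that $\theta<0$ in two dimensions. The purpose of this paper is to prove it.

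The model is defined in Section \ref{model}, earlier work is reviewed in Section \ref{known}, and the results are stated in Section \ref{results}.

\subsection{Model and assumptions}\label{model}

For $L\ge2$, place a spin $\sigma_p\in\{\pm1\}$ at each site $p$ of $\{1,\dots,L\}\times\{0,1,\dots,L\}$. The \textit{bonds} are the nearest-neighbor pairs, other than those lying within the bottom row or within the top row. The Hamiltonian is
\[
H(\sigma)=-\sum_{\text{bonds }\{p,q\}}J_{pq}\,\sigma_p\sigma_q .
\]
The couplings $J_{pq}$ are i.i.d., and we make the following assumption on their law:
\begin{equation}\tag{A}\label{A}
\text{$J_{pq}$ has an even, log-concave density $\varphi$, which is positive and $C^1$ on $[0,\infty)$.}
\end{equation}
The Gaussian, two-sided exponential, and logistic laws all satisfy \eqref{A}.

Let $H_L^{\pm}$ be the minimum of $H$ over configurations equal to $+1$ on the bottom row and $\pm1$ on the top row. The left and right sides are free. The \textit{domain wall energy} is
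\[
\Delta_L:=H_L^--H_L^+ .
\]
Its law is symmetric, and $\theta$ is defined by the expected relation $\E(\Delta_L^2)=L^{2\theta+o(1)}$.

\subsection{An overview of known results}\label{known}

The prediction $\theta<0$ is due to McMillan \cite{Mc} and to Bray and Moore \cite{BM}. Planar ground states can be computed in polynomial time by matching algorithms \cite{BMRU}, so the numerical evidence is very precise. For Gaussian couplings, Hartmann and Young \cite{HY} found $\theta=-0.282(2)$, and Khoshbakht and Weigel \cite{KW} found $\theta=-0.2793(3)$. Different boundary conditions appear to give the same exponent \cite{CBM}. For recent uses of these algorithms, see \cite{HCT,PMMF}.

Much less has been proved. Fisher and Huse \cite{FH} argued that $\theta\le(d-1)/2$ in dimension $d$. The corresponding variance bound, which here reads $\E(\Delta_L^2)\le CL$, is rigorous; see the discussion in \cite{ANSW}. We know of no better upper bound in the literature. Other rigorous work has addressed the multiplicity of ground states in the plane \cite{NS} and the half-plane \cite{ADNS}, and their sensitivity to perturbations of the couplings \cite{Ch}.

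\subsection{Results}\label{results}

\begin{thm}\label{main}
Assume \eqref{A}. There are a universal constant $c>0$ and a constant $C=C(\varphi)$ such that
\[
\E(\Delta_L^2)\le CL^{-c}\quad\text{for all }L\ge2 .
\]
In particular, $\limsup_{L\to\infty}\log\E(\Delta_L^2)/(2\log L)<0$.
\end{thm}

\begin{remark}
The exponent $c$ produced by the proof is extremely small, and we do not show that the limit defining $\theta$ exists. The theorem concerns zero temperature only. It does not prove the absence of spin glass order at positive temperature.
\end{remark}

The first step toward Theorem \ref{main} is an identity that holds on every graph. Let $G=(V,E)$ be a finite connected multigraph without loops, with $|V|\ge2$. Write
\[
\psi(s):=\P(|J_{pq}|>s),\qquad h(s):=-\psi'(s)/\psi(s),\qquad s\ge0 .
\]
By \eqref{A}, we have $\psi''\ge0$ and $h(0)>0$, and $h$ is non-decreasing. We compare two optimization problems on $G$.

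\begin{itemize}
\item For $M\subset E$, let $\partial M$ be the set of vertices having odd degree in $M$. Let $(w_e)_{e\in E}$ be i.i.d.\ with tail $\psi$, and let $T$ be an independent, uniformly random subset of $V$ of odd size. With $\oplus$ denoting symmetric difference, set
\[
u(x):=\min\Big\{\sum_{e\in M}w_e:\ \partial M=T\oplus\{x\}\Big\}.
\]
\item Replace each edge by two opposite arcs $a,\bar a$. Independently for each edge, let the costs $(W_a,W_{\bar a})$ have joint density $\psi''(s+s')$ on $(0,\infty)^2$. Let $\arb(x)$ be the least cost of a spanning tree whose edges are all directed toward $x$.
\end{itemize}

\begin{thm}\label{identity}
Assume \eqref{A}. Then $(u(x)-u(x'))_{x,x'\in V}$ and $(\arb(x)-\arb(x'))_{x,x'\in V}$ have the same law.
\end{thm}

\subsection{Notation}

In a network with conductances $c_e$, we write $|\nabla f(e)|$ for the absolute difference of $f$ across $e$, and $\EE(f):=\sum_ec_e|\nabla f(e)|^2$. If $\gamma$ is a random walk of finite length that uses $e$ an expected number $n_e$ of times, we write $\RR(\gamma):=\sum_en_e^2/c_e$. Loop edges are ignored in these sums and in all Laplacians.

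\section{Proof sketch}

By planar duality, $\Delta_L=2(u(B)-u(A))$, where $G$ is the dual graph and $A,B$ represent the two free sides of the box. The function $u$ can be described by a nested family of odd sets, as in the matching theory of Edmonds \cite{Ed1}, Edmonds and Johnson \cite{EJ}, and Seb\H{o} \cite{Se}. The function $\arb$ is described by the nested family of cycles contracted in the algorithm of Chu and Liu \cite{CL} and Edmonds \cite{Ed2}. We prove Theorem \ref{identity} by defining the first family in such a way that the two have the same law.

The contraction algorithm is local, and it resembles the cycle popping of Wilson \cite{Wi}; this analogy was developed by Ray and Sen \cite{RS}. If we contract all cycles that avoid $A$ and $B$, we are left with a random planar network. We show that $|\Delta_L|$ is at most of the order of the effective resistance between $A$ and $B$ in this network. It remains to prove that the contractions lower the resistance by a power of $L$.

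An edge carries no current once a contracted cycle surrounds it. For each face $F$ there is an exact formula
\[
\E\big[D_F\,\one_{\{F\text{ is not surrounded}\}}\big]=1,
\]
where $D_F$ is a ratio of determinants that measures how many random walk loops in the network wind around $F$. So few faces can both have polynomially large $D_F$ and border an edge that carries current. On the other hand, we prove deterministically that if the resistance is not polynomially small, then most of the energy is dissipated next to faces with polynomially large $D_F$. These two statements are incompatible with having $L$ disjoint paths from $A$ to $B$, each of which must drop the full voltage.

The deterministic statement is the longest part of the argument, because the network may be very anisotropic at every scale. We work in the rectangle tiling of Brooks, Smith, Stone, and Tutte \cite{BSST}, and choose the aspect ratios of our annuli adaptively.

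\section{General preliminaries}

\subsection{From spins to $T$-joins}\label{duality}

We recall the standard reduction \cite{BMRU}. Let $G_L$ be the plane graph with one vertex in each plaquette, a vertex $A$ to the left of the box, a vertex $B$ to its right, and one edge crossing each bond. The vertices $A$ and $B$ lie on the outer face. There are fewer than $L^2$ bounded faces, one for each spin not in the top or bottom row, and each has at most four edges. The $L^2$ horizontal edges form $L$ edge-disjoint paths of length $L$ from $A$ to $B$.

A spin configuration determines the set $M'$ of edges that cross bonds with $\sigma_p\ne\sigma_q$. This is a bijection onto $\{M':\partial M'=\varnothing\}$ for the boundary condition of $H_L^+$, and onto $\{M':\partial M'=\{A,B\}\}$ for that of $H_L^-$. Let $M_0=\{e:J_e<0\}$ and $w_e=|J_e|$. Then
\[
H(\sigma)=-\sum_ew_e+2\sum_{e\in M'\oplus M_0}w_e .
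\]
Since $M_0$ is a uniformly random set of edges, $T:=\partial M_0\oplus\{A\}$ is a uniformly random odd set, independent of $w$. Hence
\begin{equation}\label{dual}
\Delta_L=2\big(u(B)-u(A)\big).
\end{equation}

\subsection{The contraction algorithm}

Return to a general graph $G$. Consider a family of nonempty subsets of $V$ that contains all singletons, and in which any two members are nested or disjoint. The \textit{children} of a member are the maximal members properly contained in it. A \textit{nest} $\NN$ is such a family together with a directed cycle through the children of each non-singleton member. That is, the children are cyclically ordered as $S_1,\dots,S_k$, and each $S_i$ has an \textit{exit arc} from a vertex of $S_i$ to a vertex of $S_{i+1}$.

The edges used by these cycles are \textit{cycle edges}. When $k=2$, the two arcs may come from the same edge, which is then called \textit{doubled}. Every other cycle is called \textit{proper}. The maximal members of $\NN$ are its \textit{blocks}.

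A \textit{state} consists of a nest, an exit arc leaving each of some of its blocks, and a \textit{width} $y_S>0$ for each member that has an exit arc. Blocks without an exit arc are \textit{idle} and have width $0$. The \textit{load} of an arc $a=(x,x')$, and that of its edge $e$, are
\[
\ell_a:=\sum_{S\ni x,\ S\not\ni x'}y_S,\qquad \rho_e:=\ell_a+\ell_{\bar a}.
\]
The state \textit{fits} the costs if $W_a=\ell_a$ for all exit arcs, and $W_a>\ell_a$ for all other arcs.

The algorithm starts with idle singletons and has two kinds of moves.
\begin{itemize}
\item \textit{Grow.} Raise the width of an idle block $S\ne V$ until $\ell_a=W_a$ for some arc $a$ leaving $S$. Make $a$ the exit arc of $S$.
\item \textit{Merge.} If the exit arcs of some blocks form a directed cycle, add the union of these blocks as a new idle block.
\end{itemize}
Just before $S$ grows, the loads of the arcs leaving $S$ are linear in the costs of arcs inside $S$. So almost surely there are no ties. If all moves are permitted, the algorithm ends with $V$ as the only block, and the theorem of Chu, Liu, and Edmonds \cite{CL,Ed2} gives
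\begin{equation}\label{arb}
\arb(x)=\sum_{S\not\ni x}y_S\quad\text{for all }x\in V.
\end{equation}

We will also run the algorithm under a \textit{local rule}. Such a rule forbids certain moves, and its decision depends only on the block being grown or created and on the members inside that block. It may also halt the growth of a block at a prescribed width, after which the block stays idle with that width.

\begin{lemma}\label{unique}
Under a local rule, the final state almost surely does not depend on the order of the moves. It is the only state that fits the costs, obeys the rule, and admits no further permitted move.
\end{lemma}

\begin{proof}
Two moves available at the same time involve disjoint blocks. Each remains available after the other is made, and they commute. The total number of moves is bounded, so by induction the final state is unique. Any state that fits the costs and obeys the rule can be reached by treating its members in order of increasing size.
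\end{proof}

\begin{lemma}\label{density}
Fix a nest and the exit arcs of its blocks. The probability that there is a fitting state with these data, and with widths in a given Borel set, is the integral over that set of $\prod_e\psi_e$. Here
\[
\psi_e=\psi(\rho_e),\qquad \psi_e=-\psi'(\rho_e),\qquad\text{or}\qquad \psi_e=\psi''(\rho_e),
\]
according as zero, one, or both arcs of $e$ are exit arcs.
\end{lemma}

\begin{proof}
The load of the exit arc of $S$ is $y_S$ plus the widths of some members properly contained in $S$. So the linear map from the widths to the costs of the exit arcs has determinant $1$. Integrating $\psi''(s+s')$ over the permitted costs of the other arcs gives the stated factors.
\end{proof}

The same proof applies when a block is halted at a width that is a function of the widths inside it. If no edge is used by the exit arcs of two blocks, then the density can be written as
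\begin{equation}\label{factor}
\Phi(\NN,y)\prod_{\text{exit arcs of blocks}}h(\rho_e).
\end{equation}
Here $\Phi$ includes a factor $\psi(\rho_e)$ for every edge between different blocks. In particular, $\Phi$ does not depend on the exit arcs of the blocks.

\section{Proof of Theorem \ref{identity}}

Enlarge the probability space so that the pairs $(w_e,R_e)$ are independent of each other and of $T$, with density $\psi''(R)\one_{\{0<w<R\}}$. This gives $w_e$ the correct marginal law.

A \textit{marked nest} is a nest whose only block is $V$, in which the directions of the cycles are forgotten and an odd number of edges are marked on each proper cycle. Let $E_0$ be the set of unmarked cycle edges, including the doubled ones. A member with $k$ children contributes $k-1$ edges to $E_0$, modulo $2$. So for every member $S$,
\begin{equation}\label{parity}
\#\{e\in E_0:\ e\text{ has both ends in }S\}\equiv|S|-1\pmod 2 .
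\end{equation}
Give the members other than $V$ positive widths. We say that the result is a \textit{certificate} for $(T,w,R)$ if the following hold:
\begin{itemize}
\item[(i)] $w_e>\rho_e$ if $e$ is not a cycle edge, and $w_e=\rho_e$ if $e$ is marked.
\item[(ii)] $w_e=|\ell_a-\ell_{\bar a}|$ for $e\in E_0$. Moreover, $R_e=\rho_e$ if $e$ is doubled, and $R_e>\rho_e$ for the other $e\in E_0$.
\item[(iii)] $T=V\oplus\bigoplus_{e\in E_0}\{x_e\}$, where $x_e$ is the tail of the arc of $e$ with the smaller load.
\end{itemize}
The set in (iii) has odd size by \eqref{parity}.

\medskip
\noindent\textbf{Step 1.} \textit{Given a certificate, $u(r)-\sum_{S\not\ni r}y_S$ does not depend on $r$.}

Encode $M\subset E$ by a set of arcs $\vec M$ as follows. For $e\notin E_0$, take both arcs if $e\in M$, and neither otherwise. For $e\in E_0$, take the arc with the larger load if $e\in M$, and the other arc otherwise. By (i) and (ii),
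\begin{equation}\label{weak}
\sum_{e\in M}w_e+\sum_{e\in E_0}\min(\ell_a,\ell_{\bar a})\ \ge\ \sum_{a\in\vec M}\ell_a=\sum_Sy_S\,n(S),
\end{equation}
where $n(S)$ is the number of arcs of $\vec M$ leaving $S$. Equality holds if $M$ consists of cycle edges.

By (iii), we have $\partial M=T\oplus\{r\}$ if and only if the out-degree in $\vec M$ is even at $r$ and odd at every other vertex. In that case, \eqref{parity} shows that $n(S)$ is odd whenever $r\notin S$. The right side of \eqref{weak} is then at least $\sum_{S\not\ni r}y_S$.

To attain this bound, we construct $\vec M$ recursively. Given a member $S$ and a vertex $x\in S$, we choose arcs on the cycle edges inside $S$ so that $x$ has out-degree $0$ and every other vertex of $S$ has out-degree $1$. Let $S_1$ be the child containing $x$.

If the cycle of $S$ is a doubled edge, take its arc into $S_1$. Otherwise, let $e_i$ join $S_i$ to $S_{i+1}$ for $1\le i\le k$. Take the forward arc of $e_i$ if an odd number of $e_1,\dots,e_{i-1}$ are marked. Take its backward arc if an even number of $e_1,\dots,e_i$ are marked. A marked edge then contributes both arcs or neither, and an unmarked edge contributes exactly one. No chosen arc leaves $S_1$, because the total number of marks is odd. Exactly one chosen arc leaves each other child. Now recurse in $S_1$ with the vertex $x$, and in each other child with the tail of that arc.

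Starting from $(V,r)$, we obtain $n(S)=\one_{\{r\notin S\}}$ for every member $S$, as required.

\medskip
\noindent\textbf{Step 2.} \textit{There is at most one certificate for $(T,w,R)$.}

By Step 1, we have $|\nabla u(e)|=|\ell_a-\ell_{\bar a}|<\rho_e$ for every edge. Hence $E_0=\{e:|\nabla u(e)|=w_e\}$ is determined by $(T,w)$. Define the \textit{level} of a member by
\[
m(S):=u(x)+\sum_{S':\,x\in S'\subsetneq S}y_{S'},
\]
which by Step 1 does not depend on $x\in S$. For $e=\{x,x'\}$, let $S(e)$ be the smallest member containing both ends. Then $2m(S(e))=u(x)+u(x')+\rho_e$. Set
\[
2m_e:=u(x)+u(x')+\begin{cases}R_e&\text{if }e\in E_0,\\ w_e&\text{otherwise.}\end{cases}
\]
We have $m(S(e))\le m_e$, with equality for marked and doubled edges.

Fix $t\in\mathbb R$. Let $\mathcal P_t$ be the partition of $V$ into the maximal members of level at most $t$ and the remaining singletons. We claim that $\mathcal P_t$ is the finest partition such that
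\begin{itemize}
\item[(a)] every edge with $m_e\le t$ lies inside a part, and
\item[(b)] the edges of $E_0$ joining different parts form a forest on the set of parts.
\end{itemize}
Property (a) holds for $\mathcal P_t$ because $m(S(e))\le m_e$. Suppose some cycle violates (b), and let $S$ be maximal among the sets $S(e)$ for $e$ on this cycle. The cycle stays in $S$, and its edges with $S(e)=S$ form a nonempty closed trail on the children of $S$. This is impossible, since the unmarked edges of the cycle of $S$ form a forest.

Conversely, take any partition satisfying (a) and (b), and a member $S$ with $m(S)\le t$. By induction, each child of $S$ lies inside a part. By (a), so does each marked or doubled edge of the cycle of $S$. If any other edges of this cycle joined different parts, they would form a closed trail, contrary to (b). So $S$ lies inside a part, which proves the claim.

Thus $(T,w,R)$ determines the members and their levels. The widths are differences of levels, so they are determined too. Finally, the marked edges are those with $w_e=\rho_e$, and the cycle of $S$ consists of the marked edges and the edges of $E_0$ with $S(e)=S$.

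\medskip
\noindent\textbf{Step 3.} \textit{Compute the law of the certificate.}

Fix a marked nest and the vertices $x_e$. Condition (iii) has probability $2^{1-|V|}$. The equalities in (i) and (ii) express certain coordinates of $(w,R)$ as a linear function of the widths. This linear map is block triangular, with one diagonal block for the children of each non-singleton member.

For a doubled edge, the rows of the block are $\pm(y_1-y_2)$ and $y_1+y_2$. For a proper cycle, they are $y_i+y_{i+1}$ for marked edges and $\pm(y_i-y_{i+1})$ for unmarked ones. Since the number of marks is odd, each block has determinant $\pm2$.

Integrating out the other coordinates gives the following factors:
\begin{itemize}
\item $\psi(\rho_e)$ if $e$ is not a cycle edge;
\item $\int_{\rho_e}^\infty\psi''=-\psi'(\rho_e)$ if $e$ is on a proper cycle, whether marked or not;
\item $\psi''(\rho_e)$ if $e$ is doubled.
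\end{itemize}
These are the factors $\psi_e$ of Lemma \ref{density}. The different choices of the $x_e$ partition the space of widths, up to a null set.

Now sum over markings, and write $2^{1-|V|}$ as the product of $2^{1-k}$ over the non-singleton members, where $k$ is the number of children. A doubled edge receives the weight $2^{-1}\cdot2=1$. A proper cycle has $2^{k-1}$ markings, and so receives the weight $2^{1-k}\cdot2\cdot2^{k-1}=2$. In each case this is the number of ways to direct the cycle.

By Step 2, the events we have added are disjoint. So once marks and directions are forgotten, the certificate has the same density as the final state of the unrestricted algorithm. That density has total mass one, and hence a certificate exists almost surely. Step 1 and \eqref{arb} complete the proof. \qed

\section{Proof of Theorem \ref{main}}

From now on $G=G_L$. In the final state of the unrestricted algorithm, let $Z_A$ be the total width of the members that contain $A$ but not $B$, and define $Z_B$ symmetrically. By \eqref{dual}, \eqref{arb}, and Theorem \ref{identity},
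\begin{equation}\label{law}
\Delta_L\ \text{ has the same law as }\ 2(Z_A-Z_B).
\end{equation}

Run the algorithm with $\{A\}$ and $\{B\}$ forbidden to grow. We call this the \textit{two-root run}. At its end, the exit arcs of the blocks form a spanning forest rooted at $A$ and $B$. Each block is connected by the cycle edges inside it. Contract a spanning tree of these edges in each block, and give each edge between different blocks the conductance $c_e=h(\rho_e)$. This produces a plane network $\GG$, possibly with loop edges, having the same faces as $G$.

Let $\CC$ be the effective conductance between $A$ and $B$ in $\GG$. Applying Rayleigh monotonicity to the $L$ horizontal paths gives $\CC\ge h(0)$. Theorem \ref{main} will follow from three propositions.

\begin{prop}\label{hazard}
For all $\kappa,t>0$, we have $\P(Z_A>t,\ \CC\ge\kappa)\le e^{-\kappa t}$. The same holds for $Z_B$.
\end{prop}

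Consider any finite connected plane network with $A$ and $B$ on its outer face, and let $F$ be a bounded face. Fix a simple dual path from the outer face to $F$, and let $\omega(a)$ be the signed number of times the arc $a$ crosses it. The sum of $\omega$ along a closed walk is its winding number around $F$. For $z\ne0$, define the \textit{twisted Laplacian} on functions $g$ vanishing at $A$ and $B$ by
\[
(\LL(z)g)(x):=\sum_{a=(x,x')}c_a\big(g(x)-z^{\omega(a)}g(x')\big),\qquad x\ne A,B .
\]
Changing the dual path conjugates $\LL(z)$ by a diagonal matrix. With $\ii=\sqrt{-1}$, set
\[
D_F:=\det\LL(\ii)/\det\LL(1).
\]
For the outer face, set $D_F:=1$. We say a bounded face of $\GG$ is \textit{enclosed} if the cycle edges of the two-root run contain a circuit of $G$ surrounding it.

\begin{prop}\label{onearm}
For every bounded face $F$ of $\GG$, we have $\E\big[D_F\,\one_{\{F\text{ is not enclosed}\}}\big]=1$.
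\end{prop}

The third proposition is deterministic. Let $v$ be the voltage with $v(A)=0$ and $v(B)=1$. If $|\nabla v(e)|>0$, orient $e$ in the direction of increasing $v$, and let $F(e)$ be the face on its left.

\begin{prop}\label{planar}
There are universal constants $\alpha,\delta_0>0$ such that the following holds for $0<\delta<\delta_0$. Consider a finite connected plane network with $A\ne B$ on the outer face, in which each bounded face has a boundary walk of length at most four. Suppose that $\EE(v)=1$ and that all conductances are at least $\delta^\alpha$. Then the edges satisfying
\[
0<c_e|\nabla v(e)|\le\delta\qquad\text{and}\qquad D_{F(e)}\le\delta^{-\alpha}
\]
contribute at most $\delta^\alpha$ to $\EE(v)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Let $L$ be large, and set $\delta=L^{-1/2}$, $\eta=\delta^{\alpha/4}$, and $\kappa=h(0)/\eta$. Suppose $\CC<\kappa$. Divide all conductances of $\GG$ by $\CC$, which changes neither $v$ nor $D_F$. Then $\EE(v)=1$, and all conductances are at least $\eta$.

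The voltage drops along each horizontal path sum to at least $1$, so the drops over all horizontal edges sum to at least $L$. Divide the horizontal edges with positive drop into three classes.
\begin{itemize}
\item The edges with $c_e|\nabla v(e)|>\delta$ have total drop at most $\EE(v)/\delta=\sqrt L$.
\item The edges described in Proposition \ref{planar} have total drop at most $(L^2\delta^\alpha/\eta)^{1/2}=L\delta^{3\alpha/8}$, by Cauchy--Schwarz.
\item The remaining edges, say $N$ in number, have total drop at most $(N/\eta)^{1/2}$.
\end{itemize}
Hence $N\ge\eta L^2/4$ for large $L$.

A circuit of cycle edges lies in a single block and has $A$ and $B$ outside it. By the maximum principle, $v$ is constant on and inside such a circuit. So for each edge $e$ of the third class, $F(e)$ is a bounded face that is not enclosed, and $D_{F(e)}>\delta^{-\alpha}$. By Proposition \ref{onearm}, the expected number of such faces is at most $L^2\delta^\alpha$. Each face accounts for at most four edges, and so
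\[
\P(\CC<\kappa)\le16\,\delta^{\alpha}/\eta=16L^{-3\alpha/8}.
\]
Since $\CC\ge h(0)$, Proposition \ref{hazard} gives $\E(Z_A^4)\le24/h(0)^4$ for every $L$. Using that proposition again,
\[
\E(Z_A^2)\le2\kappa^{-2}+\sqrt{\E(Z_A^4)\,\P(\CC<\kappa)}\le CL^{-3\alpha/16}.
\]
The same bound holds for $Z_B$, and \eqref{law} finishes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{hazard}}

After the two-root run, permit all moves except the growth of $\{B\}$. Only the block containing $A$ can grow, and every new cycle passes through it. This stage ends when the exit arcs form a spanning tree directed toward $B$. Every member that the unrestricted algorithm creates afterward contains $B$. So if we measure time by the total width of the members containing $A$, then the stage lasts for time $Z_A$.

Fix $t$. Consider the pairs $(\NN,y)$ in which $\{B\}$ is a block of width $0$, all other widths are positive, and the members containing $A$ have total width $t$. We take as coordinates all the positive widths except that of the block containing $A$. Give the edges between blocks the conductances $h(\rho_e)$. Let $\mathcal T_1$ be the total weight of spanning trees of this network. Let $\mathcal T_2$ be the total weight of two-component spanning forests separating $A$ from $B$. By Lemma \ref{unique} and \eqref{factor}:
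\begin{itemize}
\item on the event $\{Z_A>t\}$, the nest and widths at time $t$ have density $\Phi\,\mathcal T_2$;
\item the nest and widths at the end of the stage, jointly with $Z_A\in dt$, have density $\Phi\,\mathcal T_1\,dt$.
\end{itemize}
In both cases $\CC$ is the same function of $(\NN,y)$. Indeed, the nest and widths of the two-root run are recovered by deleting the non-singleton members containing $A$ and setting $y_{\{A\}}=0$.

By Kirchhoff's formula, $\mathcal T_1/\mathcal T_2$ is the effective conductance of the current network. This network is obtained from $\GG$ by identifying vertices and, since $h$ is non-decreasing, by raising conductances. Hence $\mathcal T_1/\mathcal T_2\ge\CC$. Integrating over $\{\CC\ge\kappa\}$, we find that the absolutely continuous function $q(t)=\P(Z_A>t,\ \CC\ge\kappa)$ satisfies $-q'\ge\kappa q$ almost everywhere. \qed

\subsection{Proof of Proposition \ref{onearm}}

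Modify the two-root run by also forbidding every merge that would enclose $F$. This is a local rule, because a circuit of cycle edges lies in one block.

Fix $(\NN,y)$ in which $F$ is not enclosed, and form the network $\GG$ as before. Closed walks on the cycle edges of a block have winding number $0$. So merging a directed cycle of blocks encloses $F$ exactly when that cycle has nonzero winding number in $\GG$. By planarity, this number is then $\pm1$. The possible final states with the given $(\NN,y)$ therefore correspond to the choices of one exit arc for each block other than $\{A\}$ and $\{B\}$, such that every directed cycle winds around $F$.

Expanding each row of $\LL(z)$ as a sum over arcs gives Forman's formula \cite{Fo}:
\[
\det\LL(z)=\sum_{\text{choices of exit arcs}}\ \prod_{\text{exit arcs }a}c_a\prod_{\text{directed cycles }\gamma}\big(1-z^{\omega(\gamma)}\big).
\]
At $z=\ii$, a cycle of winding number $0$ contributes the factor $0$. The two directions of a winding cycle together contribute $(1-\ii)+(1+\ii)=2$. So $\det\LL(\ii)$ is the total weight of the choices described above. Since the modified run has exactly one final state, \eqref{factor} yields
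\[
\sum_{\NN:\,F\text{ not enclosed}}\int\Phi(\NN,y)\det\LL(\ii)\,dy=1 .
\]
At $z=1$, Forman's formula counts rooted forests. Thus $(\NN,y)$ has density $\Phi\det\LL(1)$ in the unmodified run, and the last display is the desired identity. \qed

\section{Proof of Proposition \ref{planar}}

The spin glass plays no role in this section. We first bound $D_F$ from below in terms of cutoff functions and random circuits around $F$. We then construct these objects for a typical face.

\subsection{Winding loops}

Fix a bounded face $F$. For a set $U$ of vertices not containing $A$ or $B$, let $\LL_U(z)$ be the corresponding principal submatrix of $\LL(z)$. We use the random walk loop measure (see \cite[Chapter 9]{LL}). It gives a rooted closed walk of length $n\ge1$ the weight $1/n$ times the product of its transition probabilities. Let $\mu_k(U)$ be the total weight of closed walks in $U$ with winding number $k$, and let $\mu_k$ be this quantity for the largest choice of $U$. Expanding the logarithm of the determinant gives
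\begin{equation}\label{loops}
\log\frac{\det\LL_U(z)}{\det\LL_U(1)}=\sum_{k\ge1}\mu_k(U)\,(2-z^k-z^{-k}),\qquad|z|=1 .
\end{equation}
In particular,
\begin{equation}\label{odd}
\log D_F\ge2\sum_{k\ge1\text{ odd}}\mu_k .
\end{equation}

The next lemma is a version, with Dirichlet conditions, of a theorem of Kenyon \cite{Ke} for graphs on an annulus. We give a direct proof.

\begin{lemma}\label{real}
All zeros of $\det\LL_U(z)$ in $\mathbb C\setminus\{0\}$ lie in $(0,\infty)\setminus\{1\}$.
\end{lemma}

\begin{proof}
For $|z|=1$ the matrix is positive definite, and $\LL_U(1/z)$ is the transpose of $\LL_U(z)$. So suppose that $|z|>1$, $z\notin(0,\infty)$, and $\LL_U(z)g=0$ with $g\ne0$. Extend $g$ by zero outside $U$.

Remove from the sphere a disc inside $F$ and a disc inside the outer face. Lift the network to the universal cover of the resulting annulus, which is a strip. Its vertices are pairs $(x,n)$ with $n\in\mathbb Z$. The function $\tilde g(x,n)=\operatorname{Re}(z^ng(x))$ is harmonic wherever it is nonzero, and it tends to $0$ as $n\to-\infty$.

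Call a connected component of $\{\tilde g>0\}$ or of $\{\tilde g<0\}$ a \textit{sign cluster}. Every sign cluster contains vertices with arbitrarily large $n$. Otherwise $|\tilde g|$ would attain its maximum on the cluster, and by harmonicity this value would propagate along a path to a lift of $A$. Only finitely many edges cross a given cross-cut of the strip. Hence only finitely many sign clusters meet $\{n\le0\}$.

Draw a simple curve from the disc in $F$ to a vertex of $F$, and continue it along a shortest path in the network to the first vertex $x_0$ with $g(x_0)\ne0$. Multiplying $g$ by a constant, we may assume that $\tilde g(x_0,n)\ne0$ for all $n$. The lifts of the curve are disjoint. They join the vertices $(x_0,n)$, in order, to one side of the strip, and they meet sign clusters only at these vertices.

Since $z\notin(0,\infty)$, the sequence $\tilde g(x_0,n)$ takes each sign for infinitely many $n<0$. So some positive cluster and some negative cluster each contain $(x_0,n)$ for infinitely many $n<0$. We can then find $n_1<n_2<n_3<n_4$ for which $(x_0,n_i)$ lies alternately in these two clusters. This gives two disjoint curves in the strip that join interlaced pairs of points on one side, which is impossible.
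\end{proof}

\begin{lemma}\label{annulus}
Let $f$ vanish outside $U$. Let $\gamma$ be a random closed walk with winding number $\pm1$, such that $f=1$ on $\gamma$. Then for all $k\ge1$,
\[
\mu_k(U)\ge\frac1k\exp\Big(-k\sqrt{\EE(f)\RR(\gamma)}\Big).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{real}, $\det\LL_U(z)$ is a constant multiple of $\prod_j(1-e^{-\lambda_j}z)(1-e^{-\lambda_j}/z)$, for some $\lambda_j>0$. Comparing with \eqref{loops}, we get $\mu_k(U)=k^{-1}\sum_je^{-k\lambda_j}$. It therefore suffices to show that if $\lambda>0$ is smaller than every $\lambda_j$, then $\lambda^2\le\EE(f)\RR(\gamma)$. This also shows that the product is not empty.

We use a discrete form of Moser's logarithmic estimate \cite{Mo}. The determinant has no zero in $[1,e^\lambda]$. By continuity and the Perron--Frobenius theorem, the twisted transition matrix has spectral radius less than $1$ throughout this interval. So $g=\LL_U(e^\lambda)^{-1}1$ is positive on $U$. For an arc $a=(x,x')$ within $U$, put $r_a=e^{\lambda\omega(a)}g(x')/g(x)$, so that $r_{\bar a}=1/r_a$. Then
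\[
0\le\sum_{x\in U}\frac{f(x)^2}{g(x)}\,(\LL_U(e^\lambda)g)(x)=\EE(f)-\sum_{e\subset U}c_e\big(f(x)r_a^{1/2}-f(x')r_a^{-1/2}\big)^2 .
\]
Since $|r^{1/2}-r^{-1/2}|\ge|\log r|$, the sum of $c_e(\log r_a)^2$ over the edges on which $f=1$ is at most $\EE(f)$. The sum of $\log r_a$ along $\gamma$ equals $\pm\lambda$. Taking expectations and applying Cauchy--Schwarz gives $\lambda^2\le\EE(f)\RR(\gamma)$.
\end{proof}

\begin{lemma}\label{multi}
Let $f_1,\dots,f_n$ take values in $[0,1]$ and vanish at $A$ and $B$. Let $\gamma_1,\dots,\gamma_n$ be random closed walks with winding number $\pm1$. Suppose that $f_r=1$ on $\gamma_r$, and that for $r<r'$,
\[
f_r=1\text{ on }\{f_{r'}>0\},\qquad f_{r'}=0\text{ on }\gamma_r .
\]
Then for every $Q>0$,
\[
\log D_F\ge\frac12e^{-\sqrt{8Q}}\sum_{r=1}^n\log\frac{Q}{\EE(f_r)\RR(\gamma_r)} .
\]
\end{lemma}

\begin{proof}
Put $b_r=\log\EE(f_r)$ and $p_r=\log(Q/\RR(\gamma_r))$. After discarding some indices, we may assume $p_r\ge b_r$ for all $r$. Set $f_{n+1}=0$ and $b_{n+1}=-\infty$. For $s\ge0$, let $N(s)$ be the largest number of triples
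\[
r_1\le q_1<r_1'\le r_2\le q_2<r_2'\le\cdots\qquad\text{such that}\qquad p_{q_l}\ge\max(b_{r_l},b_{r_l'})+s\ \text{ for all }l.
\]
We claim that
\begin{equation}\label{swings}
\int_0^\infty N(s)\,ds\ge\sum_{r=1}^n(p_r-b_r).
\end{equation}
Consider the sequence $b_1,p_1,b_2,\dots,p_n,-\infty$. Deleting two consecutive terms cannot increase $N$. If $p_r<b_{r+1}$, then deleting this pair does not decrease the right side of \eqref{swings}. So we may assume that the sequence alternately rises and falls. Let $s_0$ be the smallest gap between consecutive terms, so that $N(s)=n$ for $s\le s_0$. Deleting two terms that realize this gap lowers the right side by $s_0$. It leaves an alternating sequence with $n-1$ peaks, and so lowers the left side by at least $s_0$. The claim follows by induction.

Now fix $s$, and take $N(s)$ triples as above. For a triple $(r,q,r')$, let
\[
f=\min\big\{(2f_r-1)_+,\ (1-2f_{r'})_+\big\},\qquad U=\{f>0\}.
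\]
Then $f=1$ on $\gamma_q$, and $\EE(f)\le4(e^{b_r}+e^{b_{r'}})$. Hence $\EE(f)\RR(\gamma_q)\le8Qe^{-s}$. Since $f_1\ge f_2\ge\cdots$, the sets $U$ of different triples are disjoint. Applying Lemma \ref{annulus} to each of them with $s=2\log k$, we obtain $\mu_k\ge e^{-\sqrt{8Q}}N(2\log k)/k$. As $N$ is non-increasing, \eqref{odd} gives
\[
\log D_F\ge e^{-\sqrt{8Q}}\int_1^\infty\frac{N(2\log k)}{k}\,dk=\frac12e^{-\sqrt{8Q}}\int_0^\infty N(s)\,ds .\qedhere
\]
\end{proof}

\subsection{The rectangle tiling}

We recall the construction of \cite{BSST}. Split the outer face in two by a curve from $B$ to $A$. There are numbers $\xi_F\in[0,1]$, equal to $0$ and $1$ on the two outer faces, such that for every edge oriented in the direction of non-decreasing $v$,
\[
\xi_{\text{right face}}-\xi_{\text{left face}}=c_e|\nabla v(e)| .
\]
Let $I_e$ be the closed interval between these two numbers. For a vertex $x$, let $I_x$ be the union of the $I_e$ over the edges at $x$. This is an interval, because consecutive edges at $x$ share a face. We need the following facts.
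\begin{itemize}
\item[(T1)] If $X\in(0,1)$ is not one of the $\xi_F$, then the edges with $X\in I_e$ form a path from $A$ to $B$ along which $v$ increases. (They form an acyclic integer flow of strength one.) We call this path the \textit{vertical line} at $X$. It visits every vertex with $X\in I_x$.
\item[(T2)] The \textit{tile} of $e$ is the product of $I_e$ and the voltage interval of $e$. Its area is $c_e|\nabla v(e)|^2$. By (T1), the tiles partition $[0,1]^2$ up to a null set.
\item[(T3)] Dually, if $t\in(0,1)$ is not the voltage of a vertex, then the edges crossing level $t$ form a dual path between the two outer faces, ordered by their intervals $I_e$. If $F$ is on this path, then the winding number of a closed walk around $F$ is, up to sign, its net number of crossings of level $t$ by edges with $I_e\subset[0,\xi_F]$.
\end{itemize}

Let $K$ be a large universal integer, to be fixed in Lemma \ref{typical}, and set
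\[
m:=\Big\lfloor\frac{\log(1/\delta)}{61\log K}\Big\rfloor .
\]
We assume that $m$ is large and that all conductances are at least $K^{-m}$.

For $0\le i\le2m$, a \textit{column} of generation $i$ is one of the $K^{30i}$ equal closed intervals into which the horizontal side $[0,1]$ is divided. For $0\le j\le10m$, a \textit{slab} of generation $j$ is one of the $K^{j}$ equal closed intervals of the vertical side.

Subdivide each edge into resistors in series, so that no edge has a multiple of $K^{-10m}$ in the interior of its voltage interval. This preserves $v$ and the $\xi_F$. It also preserves $D_F$, since eliminating the new vertices by a Schur complement multiplies $\det\LL(z)$ by a constant independent of $z$. Each slab $J$ now defines a subnetwork, induced by the vertices with voltage in $J$.

Let $I$ be a column and $J$ a slab. A vertex $x$ of this subnetwork is \textit{left} if $I_x$ meets $(-\infty,\min I]$, and \textit{right} if $I_x$ meets $[\max I,\infty)$. Call the box $I\times J$ \textit{weak} if there is a $[0,1]$-valued function on the subnetwork that is $0$ at left vertices, is $1$ at right vertices, and has energy at most $|I|/|J|$. Otherwise call the box \textit{strong}. A weak box remains weak when $J$ is replaced by a slab contained in it.

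If the box is strong, then Thomson's principle provides a random path $\pi$ in the subnetwork, from a left vertex to a right vertex, with
\begin{equation}\label{thomson}
\RR(\pi)\le|J|/|I| .
\end{equation}
(If some vertex is both left and right, take the path consisting of that vertex.) After shortening $\pi$, we may assume that $I_x$ meets $I$ for each of its vertices. These intervals cover $I$, so $\pi$ meets every vertical line at a point of $I$.

\subsection{A typical point of the tiling}

Let $(\xi,t)$ be a uniformly random point of $[0,1]^2$. Write $I^{i}$ and $J^{j}$ for the column and slab of generations $i$ and $j$ that contain $\xi$ and $t$.

\begin{lemma}\label{thin}
With probability at least $1-K^{-m}$, every box $I\times J$ with $I\subset I^m$ is strong.
\end{lemma}

\begin{proof}
For a bounded face $F$, let $\var_Ff$ be the total variation of $f$ along its boundary. This boundary has total resistance at most $4K^m$, and each edge is counted at most twice among all faces. So by Cauchy--Schwarz,
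\begin{equation}\label{faces}
\sum_F(\var_Ff)^2\le8K^m\,\EE(f).
\end{equation}
The same holds in a slab, if we sum over the faces whose boundaries lie in the slab. Let $Y$ be the sum of $(\var_Fv)^2$ over the bounded faces with $\xi_F\in I^m$. By \eqref{faces}, its mean is at most $16K^{-29m}$. So $Y\le16K^{-28m}$ with probability at least $1-K^{-m}$. Assume this is the case.

Suppose that $I\subset I^m$ and that $f$ shows $I\times J$ to be weak. Take a generic level in the middle third of $J$, and follow the dual path of (T3). The function $f$ is $0$ on the first edge whose interval meets $I$, and $1$ on the last. The faces between these edges have $\xi_F\in I$. Their boundaries lie in the slab, since $\var_Fv\le\sqrt Y\le|J|/3$. So the sum of $\var_Ff$ over these faces is at least $1$. Integrating over the level and using \eqref{faces},
\[
\frac{|J|}{3}\le\sum_F\var_Fv\cdot\var_Ff\le\Big(Y\cdot8K^m\frac{|I|}{|J|}\Big)^{1/2}.
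\]
This gives $|J|^3\le1152K^{-57m}$, which contradicts $|J|\ge K^{-10m}$.
\end{proof}

Say that a generation $i\ge1$ is \textit{flanked at $j$} if $I^{i-1}$ contains two columns of generation $i$, one on each side of $I^i$, that form weak boxes with $J^j$. Let $i(j)$ be the largest generation flanked at $j$, or $0$ if there is none. The sequence $i(j)$ is non-decreasing. On the event of Lemma \ref{thin}, it is at most $m$.

Call $i\in\{1,\dots,2m\}$ an \textit{exceptional column index} if either
\begin{itemize}
\item $I^i$ is the first or last column of generation $i$ in $I^{i-1}$, or
\item $I^i\times J^j$ is weak for some $j$ with $i(j)<i$.
\end{itemize}
Call $i\in\{1,\dots,2m-1\}$ \textit{good} if neither $i$ nor $i+1$ is exceptional. Let $g(j)$ be the smallest good index larger than $i(j)$. It exists whenever $i(j)\le m$ and there are fewer than $m/60$ exceptional column indices. The sequence $g(j)$ is non-decreasing, and the box $I^{g(j)}\times J^j$ is strong.

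Finally, consider the slabs of generation $j$ in $J^{j-1}$ that form strong boxes with $I^{g(j)}$. Call $j\in\{1,\dots,10m\}$ an \textit{exceptional slab index} if $J^j$ is one of the two highest or two lowest of these slabs.

We say that $(\xi,t)$ is \textit{typical} if the event of Lemma \ref{thin} holds, there are fewer than $m/60$ exceptional column indices, and there are fewer than $m$ exceptional slab indices.

\begin{lemma}\label{typical}
If $K$ is large enough, then $(\xi,t)$ is typical with probability at least $1-3\cdot2^{-m}$.
\end{lemma}

\begin{proof}
There are at most $2^{12m+1}$ non-decreasing maps $\iota:\{0,\dots,10m\}\to\{0,\dots,2m\}$. Fix one, and let $j_i$ be the last $j$ with $\iota(j)<i$, if there is one. Suppose that $i(\cdot)=\iota$ and that $i$ is exceptional for the second reason. Then $I^i\times J^{j_i}$ is weak, but $i$ is not flanked at $j_i$. So $I^i$ is the first or last column of generation $i$ in $I^{i-1}$ that forms a weak box with $J^{j_i}$.

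Thus, on $\{i(\cdot)=\iota\}$, an exceptional index $i$ forces $I^i$ to be one of at most four columns determined by $\iota$, $t$, and $I^{i-1}$. We reveal $t$, and then $I^1,I^2,\dots$ in turn. A union bound over $\iota$ and over the set of exceptional indices gives
\[
\P(\text{at least }m/60\text{ exceptional column indices})\le2^{12m+1}\,2^{2m}\,(4/K)^{m/60}.
\]
Similarly, on $\{g(\cdot)=\iota\}$, an exceptional index $j$ forces $J^j$ to be one of at most four slabs determined by $\iota$, $\xi$, and $J^{j-1}$. Hence
\[
\P(g(\cdot)\text{ exists, and there are at least }m\text{ exceptional slab indices})\le2^{12m+1}\,2^{10m}\,(4/K)^{m}.
\]
Both bounds are at most $2^{-m}$ when $K$ is large. Combining them with Lemma \ref{thin} completes the proof.
\end{proof}

\subsection{Cutoffs and circuits}

Fix a typical point $(\xi,t)$ that is not on the boundary of any tile or box. Suppose it lies in the tile of an edge $e$ with $|I_e|\le\delta$, and let $F=F(e)$. The \textit{core} of a slab is what remains when its top and bottom slabs of the next generation are removed; we take it to be closed.

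Let $j$ be a slab index that is not exceptional. Then $J^j$ lies in the core of $J^{j-1}$. We associate two objects to $j$.

\medskip
\noindent\textbf{The cutoff at $j$.} Let $i=i(j-1)$. Let $\chi$ equal $1$ on the core of $J^{j-1}$, vanish outside $J^{j-1}$, and be linear in between. If $i\ge1$, let $f'$ and $f''$ be the functions attached to the weak boxes on the left and right of $I^i\times J^{j-1}$. Set
\[
f=\min\{f',\ 1-f'',\ \chi\circ v\}
\]
on the slab $J^{j-1}$, and $f=0$ elsewhere. If $i=0$, set $f=\chi\circ v$. Then $f$ vanishes at $A$ and $B$, and:
\begin{itemize}
\item[(F1)] $f(x)=1$ if $I_x$ meets $I^i$ and $v(x)$ is in the core of $J^{j-1}$;
\item[(F2)] if $i\ge1$ and $f(x)>0$, then $I_x\subset I^{i-1}$ and $v(x)$ is in the interior of $J^{j-1}$.
\end{itemize}
When $i\ge1$, (F2) shows that $f$ varies only on edges whose tiles lie in $I^{i-1}\times J^{j-1}$. By (T2), the energy of $\chi\circ v$ on these edges is at most $2|I^{i-1}|K^j$. Adding the energies of $f'$ and $f''$, we get
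\begin{equation}\label{cutoff}
\EE(f)\le4K^{\,j-30(i-1)} .
\end{equation}
This bound also holds when $i=0$.

\medskip
\noindent\textbf{The circuit at $j$.} Let $g=g(j)$. Take the nearest slabs of generation $j$ above and below $J^j$ that form strong boxes with $I^g$. Both lie in the core of $J^{j-1}$, because $j$ is not exceptional. Let $\pi^+$ and $\pi^-$ be random paths across these two boxes, as in \eqref{thomson}.

Put $b=|I^{g+1}|/2$. Let $X_1$ and $X_2$ be uniformly distributed on the leftmost and rightmost subintervals of $I^g$ of length $b$. Each of $\pi^\pm$ meets the vertical lines at $X_1$ and $X_2$. Let $\gamma$ be the closed walk that follows $\pi^+$ from the first line to the second, descends the second line, returns along $\pi^-$, and ascends the first line. Since $g$ is good, $I^{g+1}$ is at distance at least $2b$ from the ends of $I^g$. So every vertex $x$ of $\gamma$ satisfies:
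\begin{itemize}
\item[(C1)] $I_x$ meets $I^g$, and $v(x)$ is in the core of $J^{j-1}$;
\item[(C2)] either $I_x\not\subset I^{g+1}$, or $v(x)$ is not in the interior of $J^j$.
\end{itemize}

We have $\xi-\delta\le\xi_F\le\xi$ and $\delta\le K^{-61m}\le b$. Hence $X_1<\xi_F<X_2$, and in particular $F$ is a bounded face. The walk $\gamma$ crosses level $t$ once on each vertical line and nowhere else. By (T3), it has winding number $\pm1$ around $F$.

It remains to estimate $\RR(\gamma)$. Let $I$ be the range of $X_1$. The first vertical piece uses an edge $e'$ with probability at most $|I_{e'}\cap I|/b$. Since $|I_{e'}|=c_{e'}|\nabla v(e')|$, the value of $\RR$ for this piece is at most
\[
\frac1{b^2}\sum_{e'\text{ in the slab }J^{j-1}}|I_{e'}\cap I|\,|\nabla v(e')|=\frac{|J^{j-1}|}{b}.
\]
The same bound holds for the second vertical piece. Combining the four pieces and using \eqref{thomson},
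\begin{equation}\label{circuit}
\RR(\gamma)\le4\Big(\frac{2|J^j|}{|I^g|}+\frac{2|J^{j-1}|}{b}\Big)\le24K^{\,30(g+1)-(j-1)} .
\end{equation}

\subsection{Completing the proof}

Call $j\in\{1,\dots,10m\}$ \textit{usable} if it is not exceptional and $g(j-1)=g(j)$. There are at least $7m$ usable indices. List the good indices in increasing order, and keep every third one. For one of the three ways of doing so, at least $2m$ usable indices $j$ have $g(j)$ among those kept.

Let $g_1<\dots<g_n$ be the kept values that are attained by usable indices. Let $n_r$ be the number of usable $j$ with $g(j)=g_r$, and let $j_r$ and $j_r'$ be the first and last of them. Let $g_r^-$ be the good index preceding $g_r$ in the full list, or $0$ if there is none. By the definition of $g$, and since we kept every third good index,
\begin{equation}\label{order}
g_r^-\le i(j_r-1)<g_r,\qquad\text{and}\qquad g_{r'}^-\ge g_r+2\ \text{ for }r<r' .
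\end{equation}
Fewer than $m/30$ indices fail to be good, and so
\begin{equation}\label{budget}
\sum_rn_r\ge2m,\qquad30\sum_r(g_r-g_r^--1)\le m .
\end{equation}

Let $f_r$ be the cutoff at $j_r$, and let $\gamma_r$ be the circuit at $j_r'$. We check the hypotheses of Lemma \ref{multi}. The core of $J^{j_r'-1}$ is contained in the core of $J^{j_r-1}$. So (C1), (F1), and \eqref{order} show that $f_r=1$ on $\gamma_r$.

Next suppose that $r<r'$ and $f_{r'}(x)>0$. By (F2) and \eqref{order}, we have $I_x\subset I^{g_r+1}$, and $v(x)$ is in the interior of $J^{j_r'}$. Then $f_r(x)=1$ by (F1), and $x$ is not on $\gamma_r$ by (C2).

Set $Q=96K^{92}$. Since $n_r\le j_r'-j_r+1$, the bounds \eqref{cutoff} and \eqref{circuit} give
\[
\EE(f_r)\RR(\gamma_r)\le96K^{\,30(g_r-g_r^-+2)+1-(j_r'-j_r)}\le Q\,K^{\,30(g_r-g_r^--1)-n_r}.
\]
Lemma \ref{multi} and \eqref{budget} now yield
\[
\log D_F\ge\beta m,\qquad\text{where}\quad\beta:=\tfrac12e^{-\sqrt{8Q}}\log K .
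\]

We have shown that if $0<c_e|\nabla v(e)|\le\delta$ and $D_{F(e)}<e^{\beta m}$, then almost no point in the tile of $e$ is typical. By (T2) and Lemma \ref{typical}, such edges contribute at most $3\cdot2^{-m}$ to $\EE(v)$. Since $m$ is of order $\log(1/\delta)$, we can choose universal $\alpha,\delta_0>0$ such that
\[
\delta^\alpha>\max\{K^{-m},\ 3\cdot2^{-m},\ e^{-\beta m}\}\quad\text{for all }\delta<\delta_0 .
\]
This proves Proposition \ref{planar}, and with it Theorem \ref{main}. \qed

\section{Open problems}

\begin{enumerate}
\item Show that the limit defining $\theta$ exists, and obtain a bound of reasonable size. By Theorem \ref{identity}, these are questions about minimum spanning arborescences.
\item Prove that the domain wall free energy tends to zero at positive temperature, and that there is no spin glass order. We know of no analog of Theorem \ref{identity} at positive temperature.
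\item Treat coupling distributions that are not unimodal. For $\pm1$ couplings, $\Delta_L$ is an integer, and simulations indicate that it remains of order one \cite{HY}.
\item Prove that the ground state on $\mathbb Z^2$ is unique up to a global flip. This would require control of boundary conditions that depend on the couplings.
\end{enumerate}

\end{document}
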